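# Virtually compact special groups are conjugacy separable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every virtually compact special group is conjugacy separable. This was known for hyperbolic groups (Minasyan–Zalesskii) and for virtually toral relatively hyperbolic groups (Chagas–del Río–Zalesskii). The main step is to construct, in every compact special group, a hierarchy whose members remain convex-cocompact under all automorphisms.

## 1. Introduction

A group is *conjugacy separable* if any two non-conjugate elements have non-conjugate images in some finite quotient. It is *hereditarily* conjugacy separable if all its finite-index subgroups are conjugacy separable. A group is *virtually compact special* if it has a finite-index subgroup that is the fundamental group of a compact special cube complex [HW1].

Minasyan [M] proved that virtual retracts of right-angled Artin groups, and hence compact special groups, are hereditarily conjugacy separable. Conjugacy separability does not pass to finite extensions in general [G], and Minasyan and Zalesskii [MZ, §1] left open whether every virtually compact special group is conjugacy separable. The best previous results known to me are the following.

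* Minasyan and Zalesskii [MZ] proved this for hyperbolic groups. They also showed that, in any virtually compact special group, conjugacy classes of elements of prime order are closed in the profinite topology.
* Chagas, del Río and Zalesskii [CRZ, Theorem 1.1] proved conjugacy separability for finite extensions of virtual retracts of compact special *toral relatively hyperbolic* groups. They deduced it for standard arithmetic lattices in SO(1,n).
* Boggi and Zalesskii [BZ] extended the result on elements of prime order to elements of prime-power order. They treated all torsion elements under a hypothesis on normalisers of finite solvable subgroups, which they verified in the toral relatively hyperbolic case.

We remove all hyperbolicity assumptions.

**Theorem A.** *Every virtually compact special group is hereditarily conjugacy separable.*

We also verify the hypothesis of Boggi and Zalesskii in general. Recall that a group $G$ is *good* if $G\to\widehat G$ induces isomorphisms on cohomology with finite coefficients.

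**Theorem B.** *Let $G$ be virtually compact special and let $Q\le G$ be finite and solvable. Then $C_G(Q)$ and $N_G(Q)$ are good and of type $FP_\infty$, and their closures in $\widehat G$ are their profinite completions. Moreover, $G\to\widehat G$ induces a bijection on conjugacy classes of finite solvable subgroups.*

**Corollary C.** *The following groups are hereditarily conjugacy separable:*

1. *all groups commensurable with a finitely generated right-angled Artin group;*
2. *all finitely generated Coxeter groups with no irreducible affine parabolic subgroup of rank at least 3;*
3. *all groups commensurable with a finite direct product of cocompact standard arithmetic lattices in groups $\mathrm{SO}(1,n_i)$ and finitely generated free or abelian groups.*

These groups are virtually compact special: see [CMü, HW2] for (2) and [BHW] for (3). For Coxeter groups, conjugacy separability was known in the hyperbolic case [MZ] and for even Coxeter groups without $(4,4,2)$ triangles [CMi].

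Our method also recovers the virtual retracts allowed in [CRZ] (Remark 8.1). We make no claim about finite extensions of arbitrary virtual retracts of right-angled Artin groups.

**Method.** Let $H\lhd G$ be compact special and of finite index. Section 2 shows that torsion in $G$ can be handled one prime at a time, provided $H$ has a suitable $G$-invariant family of subgroups containing a hierarchy. The family of all convex-cocompact subgroups is not invariant. For example, if $\psi\colon F_2\to\mathbb Z$ is non-zero, the involution $(f,n)\mapsto(f,\psi(f)-n)$ of $F_2\times\mathbb Z$ sends $F_2$ to a subgroup whose intersection with $F_2$ is infinitely generated. Such shearing occurs only along finitely many conjugacy classes of abelian subgroups, a viewpoint I take from Fioravanti [F1, F2]. In Sections 4–7 we build splittings in which the relevant cyclic subgroups are elliptic, and then add deep subgroups of them to the vertex and edge groups. This is inspired by the augmented hierarchies of [AGM, E].

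## 2. Separable systems

"Closed" and "open" refer to the profinite topology, and a bar denotes closure in the profinite completion. We say that $H$ *induces the full topology* on $S\le H$ if every finite-index subgroup of $S$ is open in the induced topology; then $\overline S=\widehat S$. Actions on trees have no inversions, and a *cell* is a vertex or an edge.

Let $H$ be residually finite and of finite cohomological dimension. Let $\mathcal F$ be a family of subgroups that contains $H$ and is closed under conjugation, finite intersections and passage to finite-index subgroups. Abelian members of $\mathcal F$ have *height* 0. A member has height at most $n+1$ if some finite-index subgroup of it acts on a tree with all cell stabilisers in $\mathcal F$ and of height at most $n$. Restricting actions shows that height is monotone under inclusion.

We call $\mathcal F$ a *separable system* if:

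* **(S1)** all its members are finitely generated;
* **(S2)** $SS'$ is closed in $H$ for all $S,S'\in\mathcal F$;
* **(S3)** $H$ has finite height.

Fix a separable system. By (S2) all finite-index subgroups of members are closed, so $H$ induces the full topology on every member.

**Lemma 2.1.** *Every $S\in\mathcal F$ is good and of type $FP_\infty$.*

*Proof.* Both properties are commensurability invariants and hold for finitely generated abelian groups. By induction on height and (S1), we may assume that $S$ acts cocompactly on a tree whose stabilisers lie in $\mathcal F$ and have both properties. Then $S$ is $FP_\infty$.

By [Se, I.2.6], goodness means that every $\xi\in H^n(S,M)$, with $M$ finite and $n\ge1$, vanishes on a finite-index subgroup. This is automatic for $n=1$, so let $n\ge2$. The stabilisers are good and carry the full topology. After passing to a finite-index subgroup we may therefore assume that $\xi$ vanishes on all vertex groups. By Mayer–Vietoris, $\xi$ then comes from classes of degree $n-1$ on the edge groups. A further finite-index subgroup kills these classes, and hence $\xi$. ∎

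An *$\mathcal F$-coset* is a left coset of a member of $\mathcal F$.

**Lemma 2.2.** *For finitely many $\mathcal F$-cosets $C_i$ we have $\overline{\bigcap C_i}=\bigcap\overline{C_i}$.*

*Proof.* It suffices to treat two cosets $C,C'$, of $S,S'$ respectively. Let $\gamma\in\overline C\cap\overline{C'}$ and let $U\lhd H$ have finite index. There are cosets $a(S\cap U)\subset C$ and $b(S'\cap U)\subset C'$ whose closures contain $\gamma$. Then $a^{-1}b$ lies in the closure of $(S\cap U)(S'\cap U)$, hence in that product. So the two smaller cosets intersect, giving a point of $C\cap C'\cap\gamma\overline U$. ∎

**Lemma 2.3.** *Let $S\in\mathcal F$, and let $\alpha\in\operatorname{Aut}S$ satisfy $\alpha^p=1$ with $p$ prime.*

*(a) The fixed subgroup $S^\alpha$ is finitely generated.*

*(b) If $\sigma\in\widehat S$ and $c=\sigma^{-1}\alpha(\sigma)\in S$, then $c=s^{-1}\alpha(s)$ for some $s\in S$.*

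*Proof.* Let $E=S\rtimes\langle x\rangle$, where $x$ has order $p$ and acts by $\alpha$.

(b) In a residually finite good group of finite virtual cohomological dimension, elements of prime order have closed conjugacy classes [MZ, Theorem 1.5]. So $cx=\sigma^{-1}x\sigma$ is conjugate to $x$ in $E$, and the conjugator can be taken in $S$.

(a) This is known (compare [Ham]), but we give the argument. Put $L=S^\alpha$ and $N=N_E(\langle x\rangle)=L\times\langle x\rangle$, and fix $n>\operatorname{cd}S$. By Brown's formula [Br, X.7.4], on $\mathbb F_pE$-modules $H^n(E,-)$ is the product of the functors $H^n(N_E(C),-)$, over the conjugacy classes of subgroups $C$ of order $p$. Since $E$ is $FP_\infty$, the factor $H^n(N,-)$ commutes with direct limits of $\mathbb F_pE$-modules. Every $\mathbb F_pN$-module is a natural direct summand of the restriction of its induced module, so the same holds for $\mathbb F_pN$-modules.

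By the Künneth formula, $H^0(L,-)$ is a natural direct summand of $H^n(N,-)$ on modules with trivial $x$-action. So $H^0(L,-)$ commutes with direct limits of $\mathbb F_pL$-modules. Apply this to $\varinjlim\mathbb F_p[L/L_i]=\mathbb F_p$, where $L_i$ runs over the finitely generated subgroups of $L$. Some $\mathbb F_p[L/L_i]$ has a non-zero invariant vector, so some $L_i$ has finite index. ∎

**Proposition 2.4.** *Let $\alpha\in\operatorname{Aut}H$ preserve $\mathcal F$, with $\alpha^p=1$ for a prime $p$. Put $L=H^\alpha$. Then $\widehat H^\alpha=\overline L=\widehat L$, and the finite-index subgroups of the groups $L\cap S$, $S\in\mathcal F$, form a separable system in $L$.*

*Proof.* For $S\in\mathcal F$ put $S^*=\bigcap_i\alpha^i(S)\in\mathcal F$. Then $L\cap S=(S^*)^\alpha$ is finitely generated by Lemma 2.3(a).

*Step 1: if the closure of an $\mathcal F$-coset $C$ contains an $\alpha$-fixed point $\lambda$, then $C\cap L\ne\emptyset$.* Let $C$ be a coset of $S$. By Lemma 2.2, $\bigcap_i\alpha^i(C)$ is a coset $cS^*$ with $\lambda$ in its closure. It is $\alpha$-invariant, so $c^{-1}\alpha(c)\in S^*$. Writing $\lambda=c\sigma^{-1}$ with $\sigma\in\widehat{S^*}$ gives $c^{-1}\alpha(c)=\sigma^{-1}\alpha(\sigma)$. By Lemma 2.3(b) this equals $s^{-1}\alpha(s)$ for some $s\in S^*$, and then $cs^{-1}\in C\cap L$.

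Applying Step 1 to cosets of finite-index subgroups gives $\widehat H^\alpha=\overline L$.

*Step 2: $(L\cap S)S'$ is closed in $H$ for $S,S'\in\mathcal F$.* If $h\in H$ lies in its closure, then $\overline S\cap\overline{hS'}$ contains an $\alpha$-fixed point. By Lemma 2.2 and Step 1, $L\cap S\cap hS'\neq\emptyset$, as required. It follows that $(L\cap S)(L\cap S')=L\cap(L\cap S)S'$ is closed too.

*Step 3: $H$ induces the full topology on $M=L\cap S$, for every $S\in\mathcal F$.* We use induction on the height of $S$, the abelian case being clear. Passing to finite index, assume that $S$ acts on a tree $T$ with stabilisers $S_\sigma\in\mathcal F$ of smaller height. Choose an $M$-cocompact subtree $T'$, and let $f$ be a homomorphism from $M$ to a finite group. We show that $\ker f$ is open in the induced topology.

By induction there is a finite-index $U\lhd H$ such that $f$ kills the vertex stabilisers of $M_1=M\cap U$ in $T'$. So $f|_{M_1}$ factors through the fundamental group of the finite graph $M_1\backslash T'$. The sets $M_1S_\sigma$ are closed by Step 2. Hence there is a finite-index subgroup $S_1\le S$ containing $M_1$ for which $M_1\backslash T'\to S_1\backslash T$ is injective. Then $\pi_1(M_1\backslash T')$ is a free factor of $\pi_1(S_1\backslash T)$, so $f|_{M_1}$ extends to $S_1$. The kernel of the extension is open in $S$, which proves Step 3.

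By Step 3, every finite-index subgroup of $L\cap S$ is a finite union of cosets of some $L\cap S\cap U$ with $U$ of finite index in $H$. So Step 2 gives (S2) for the new family. Property (S3) follows by restricting actions. ∎

**Theorem 2.5.** *Let $H\lhd G$ have finite index and carry a $G$-invariant separable system. Let $Q\le G$ be finite and solvable.*

*(a) $C_H(Q)$ carries a separable system, and $H$ induces the full topology on it.*

*(b) If $\gamma\in\widehat H$ and $\gamma^{-1}Q\gamma\subset G$, then $\gamma\in\overline{C_H(Q)}\,H$.*

*In particular, elements of finite order in $G$ have closed conjugacy classes.*

*Proof.* We use induction on $|Q|$; the system in (a) will consist of the finite-index subgroups of the groups $C_H(Q)\cap S$, $S\in\mathcal F$. Choose $Q_0\lhd Q$ of prime index $p$ and $x\in Q\setminus Q_0$. Conjugation by $x$ is an automorphism $\alpha$ of $L_0=C_H(Q_0)$ that preserves its system, with $\alpha^p=1$ and $L_0^\alpha=C_H(Q)$. Proposition 2.4 gives (a).

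For (b), induction lets us assume $\gamma\in\overline{L_0}=\widehat{L_0}$. Then $\gamma^{-1}\alpha(\gamma)\in G\cap\overline{L_0}=L_0$. By Lemma 2.3(b) it equals $l^{-1}\alpha(l)$ with $l\in L_0$. Thus $\gamma l^{-1}\in\widehat{L_0}{}^\alpha=\overline{C_H(Q)}$. The last assertion follows from (b) for cyclic $Q$, since $\widehat G=\widehat HG$. ∎

## 3. Right-angled Artin groups

We first recall standard facts; see [HW1], [Sv], [F1, §§2–3] and [Sh, §3]. Let $A$ be the right-angled Artin group of a finite graph with vertex set $V$, and put $q=|V|$. Let $X$ be the universal cover of its Salvetti complex, with vertex set $A$ and edge-path metric $d$. Points of $X$ always mean vertices.

**Hyperplanes and gates.** A hyperplane *crosses* a set if it separates two of its points. Hyperplanes are labelled by $V$, and those with a given label are pairwise disjoint, hence dual to a tree. No element of $A$ swaps the halfspaces of a hyperplane. For disjoint or equal hyperplanes $W,W'$, let $[W,W']$ consist of $W$, $W'$ and the hyperplanes separating them. A connected set or hyperplane crossed by $W$ and $W'$ is crossed by all of $[W,W']$.

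Convex subcomplexes have the Helly property. The gate map $\pi_C$ to a convex subcomplex $C$ is 1-Lipschitz, and $\pi_C(x)$ lies on a geodesic from $x$ to any given point of $C$. If $C'$ is convex, then $\pi_C(C')$ is convex and is crossed exactly by the hyperplanes crossing both $C$ and $C'$. It equals $C\cap C'$ when this is non-empty.

**Standard cosets.** For $\Sigma\subset V$, let $\Sigma^\perp$ be the set of vertices adjacent to every vertex of $\Sigma$, and let $A_\Sigma=\langle\Sigma\rangle$. The *standard cosets* $aA_\Sigma$ are convex, and their stabilisers are the *parabolic* subgroups. The two *sides* of the carrier of a hyperplane labelled $v$ are cosets of $A_{\{v\}^\perp}$, with the same stabiliser as the hyperplane. If $C,C'$ are standard cosets, then $\pi_C(C')$ is a standard coset with stabiliser $\operatorname{Stab}C\cap\operatorname{Stab}C'$.

**Elements.** Roots in $A$ are unique, so elements with commuting non-trivial powers commute. Parabolic subgroups are closed under taking roots.

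For $g\ne1$, let $\operatorname{Min}(g)$ be the set of $x$ such that $x^{-1}gx$ is cyclically reduced. It is the union of the *axes* of $g$, that is, the $g$-invariant geodesic lines. It is convex, is unchanged on passing to powers of $g$, and intersects every $g$-invariant convex subcomplex. The group $C_A(g)$ acts cocompactly on it.

For $x\in\operatorname{Min}(g)$, the set $\Sigma$ of letters in $x^{-1}gx$ is the *support* of $g$. The smallest parabolic subgroup containing $g$ is $\operatorname{Pc}(g)=xA_\Sigma x^{-1}$. The group $g^\perp=xA_{\Sigma^\perp}x^{-1}$ depends only on $\operatorname{Pc}(g)$.

Call $g$ *irreducible* if its support does not span a join. A *direction* is a maximal cyclic subgroup generated by an irreducible element. The join decomposition of the support writes any $g\neq1$ as a product of commuting irreducible *factors* in $\operatorname{Pc}(g)$. The directions $Z_1,\dots,Z_k$ containing them are the *directions of $g$*. Servatius's theorem says that
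$$C_A(g)=Z_1\times\dots\times Z_k\times g^\perp .$$

The normaliser of a direction is its centraliser. So we can choose a generator $z$ of each direction $Z$, equivariantly under conjugation. Put $Z^\perp=z^\perp$, $\operatorname{Min}(Z)=\operatorname{Min}(z)$ and $Z^N=\langle z^N\rangle$. Distinct commuting directions $Y,Z$ satisfy $Y\le Z^\perp$, so they have disjoint supports.

Let $\mathcal H(Z)$ be the set of hyperplanes crossing an axis of $z$. It does not depend on the axis, and $Z^\perp$ fixes each of its members. Let $d_Z(x,y)$ be the number of members of $\mathcal H(Z)$ separating $x$ from $y$. If $\|z\|$ is the translation length of $z$, then for all $x$,
$$d_Z(x,ux)=0\quad(u\in Z^\perp),\qquad d_Z(x,z^kx)=|k|\,\|z\| .$$

A direction *meets* a subgroup if their intersection is non-trivial. A subgroup is *factor-closed* if it is met by all directions of all its non-trivial elements.

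**Convex-cocompact subgroups.** A subgroup of $A$ is *convex-cocompact* if it acts cocompactly on a non-empty convex subcomplex. That subcomplex can be chosen to contain any given finite set. Such subgroups are finitely generated virtual retracts of $A$. They include the parabolic subgroups, and the class is closed under finite intersections and passage to finite index. It therefore also includes centralisers of finitely generated subgroups, centres of convex-cocompact subgroups, and directions. A group is virtually compact special if and only if a finite-index subgroup embeds convex-cocompactly in some $A$.

We use the following theorem for products of at most three subgroups.

**Product separability** (Shepherd [Sh, Theorem 1.1]). *A product of finitely many convex-cocompact subgroups is closed in $A$.*

We also need an elementary observation. If $z$ is irreducible, any two letters of its support are joined by a sequence of at most $q$ letters of the support in which consecutive letters do not commute. Choosing hyperplanes with these labels in successive periods of an axis gives:

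(∗) *Two members of $\mathcal H(Z)$ that cross a given axis more than $q$ periods apart are disjoint.*

**Lemma 3.1.** *Let $P$ act cocompactly on a convex subcomplex $K$. If infinitely many members of $\mathcal H(Z)$ cross $K$, then $Z$ meets $P$. In particular, convex-cocompact subgroups are factor-closed.*

*Proof.* Infinitely many of these hyperplanes cross one ray of an axis. By (∗), all but finitely many hyperplanes crossing that ray lie between two of them, and so cross $K$. Hence the ray stays within bounded distance of $K$. By cocompactness, two points $z^ix\neq z^jx$ on it lie in one $P$-orbit, so $z^{j-i}\in P$.

If $Z$ is a direction of $g\in P$, then $K$ contains an axis of $g$, which is crossed by all of $\mathcal H(Z)$. ∎

From now on, $\mathcal D$ denotes a union of finitely many conjugacy classes of directions.

**Lemma 3.2.** *There is $B\geq 1$ such that the following hold for all $Z,Z'\in\mathcal D$.*

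*(a) A standard coset or hyperplane crossed by more than $B$ members of $\mathcal H(Z)$ is $Z$-invariant and is crossed by all of them.*

*(b) An element fixing more than $B$ members of $\mathcal H(Z)$ lies in $Z^\perp$.*

*(c) If $Z\ne Z'$, then $|\mathcal H(Z)\cap\mathcal H(Z')|\le B$.*

*Proof.* Conjugate so that $z$ is cyclically reduced, with support $\Sigma$. By (∗), every sufficiently large subset of $\mathcal H(Z)$ contains disjoint $W,W'$ such that all labels in $\Sigma$ occur in $[W,W']$.

(a) If $W,W'$ cross a standard coset $C$, then $\pi_{A_\Sigma}(C)$ is a standard coset involving all labels in $\Sigma$, so it equals $A_\Sigma$. Thus $A_\Sigma$ stabilises $C$, and every hyperplane crossing $A_\Sigma$ crosses $C$. For a hyperplane, apply this to one of its sides.

(b) If $g$ fixes $W$ and $W'$, then it fixes each member of $[W,W']$, since it preserves labels and nesting. So for each $v\in\Sigma$ it lies in an $A_\Sigma$-conjugate of $A_{\{v\}^\perp}$. Hence $g\in\bigcap_{v\in\Sigma}A_{\Sigma\cup\{v\}^\perp}=A_\Sigma\times A_{\Sigma^\perp}$. No $v\in\Sigma$ lies in the support of its first component, so that component is trivial.

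(c) Suppose the intersection is very large. By (a), $Z'$ stabilises $A_\Sigma$, so $z'\in A_\Sigma$. For some label, the axes of $z$ and $z'$ in the dual tree overlap in a segment that is very long compared with their translation lengths. So $[z,z']$ fixes many members of $\mathcal H(Z)$. By (b), $[z,z']\in A_{\Sigma^\perp}\cap A_\Sigma=1$. Thus $z'\in C_A(z)\cap A_\Sigma=Z$. ∎

Call a $P$-set *$P$-finite* if it has finitely many orbits. Groups act on sets of subgroups by conjugation.

**Lemma 3.3.** *If $P$ is convex-cocompact, the following sets are $P$-finite:*

*(a) the subgroups $\operatorname{Pc}(g)$ with $1\neq g\in P$;*

*(b) the members of $\mathcal D$ that meet $P$;*

*(c) the commuting pairs in any $P$-finite set $\Delta\subset\mathcal D$.*

*Proof.* Let $P$ act cocompactly on a convex subcomplex $K$. Then $K$ intersects $\operatorname{Min}(g)$ for $1\ne g\in P$, which gives (a). It also gives (b), because a point lies in $\operatorname{Min}(Z)$ for only finitely many $Z\in\mathcal D$.

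For (c), enlarge $K$ so that it intersects $\operatorname{Min}(Z)$ for all $Z\in\Delta$. If $Z,Z'$ commute, then $\operatorname{Min}(Z')$ is $Z$-invariant and so intersects $\operatorname{Min}(Z)$. By the Helly property, $K\cap\operatorname{Min}(Z)\cap\operatorname{Min}(Z')\ne\emptyset$, and we conclude as in (b). ∎

## 4. A criterion for convex-cocompactness

**Proposition 4.1.** *A factor-closed virtual retract $L$ of $A$ is convex-cocompact.*

The proof is a pigeonhole argument in a product region, in the spirit of [BBKL].

*Proof.* Let $r\colon A_1\to L$ be a retraction, with $A_1$ of finite index in $A$. Uniqueness of roots gives:

(i) an element of $A_1$ with a non-trivial power in $L$ lies in $L$.

Extending $r$ to a Lipschitz map $A\to L$ and applying it to geodesics gives:

(ii) for each $R$ there is $\lambda$ such that any $x,y$ within distance $R$ of $L$ are joined by a path of length at most $\lambda d(x,y)$ that stays within $\lambda$ of $L$.

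**Claim.** *For each $R$ there is $R'$ such that, if standard cosets $C,C'$ intersect and both come within $R$ of $L$, then $C\cap C'$ comes within $R'$ of $L$.*

We first deduce the proposition. Let $K$ be the convex hull of $L$, and let $c$ be a vertex of a maximal cube of $K$. The hyperplanes of this cube cross $L$, so by (ii) their sides come uniformly close to $L$. Let $C$ be the intersection of those sides that contain $c$. By at most $q$ applications of the Claim, $C$ comes uniformly close to $L$. Maximality of the cube gives $C\cap K=\{c\}$, so $c$ is the gate in $C$ of every point of $L$. Thus $c$ is uniformly close to $L$, and $L$ acts cocompactly on $K$.

To prove the Claim, choose $x\in C$ and $y\in C'$, both within $R$ of $L$, with $n=d(x,y)$ minimal. Since $\pi_C(y)\in C\cap C'$, it suffices to bound $n$.

Every hyperplane separating $x$ from $y$ crosses $C$ or $C'$. By symmetry, assume that at least half of them cross $C$. Among these, choose $W_1,\dots,W_m$ with a common label and $m\ge n/(2q)$, listed in order from $x$ to $y$. Let $F_i$ be the side of $W_i$ facing $x$. Take a path as in (ii), and let $u_i\in F_i$ be its position just before it first crosses $W_i$.

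For an interval of indices $I=\{i,\dots,i'\}$, let $\Sigma(I)$ be the set of labels in $[W_i,W_{i'}]$. The *duration* of $I$ is the length of the path between $u_i$ and $u_{i'}$.

*Choice of scale.* Define integers $1=\ell_0\mid\ell_1\mid\dots\mid\ell_q$ recursively so that, with $\tau_j=8q^2\lambda\ell_j$,
$$\frac{\ell_{j+1}}{2q\ell_j}>[A:A_1]\cdot\#\{c\in A:d(1,c)\le\tau_j+\lambda\}.\tag{4.1}$$
We show that $m<\ell_q$, which bounds $n$. Suppose otherwise. After discarding fewer than half the indices, we have $\ell_q\mid m$ and $m\ge n/(4q)$. For each $j$, cut $\{1,\dots,m\}$ into consecutive *$j$-blocks* of length $\ell_j$.

The $q+1$ blocks containing a given index give an increasing chain of non-empty subsets of $V$, so two consecutive subsets agree. Hence, for some $j<q$, a proportion at least $1/q$ of the $j$-blocks have the same label set as the $(j+1)$-block containing them. The durations of the $j$-blocks sum to at most $4q\lambda m$, so a proportion at most $1/(2q)$ of them have duration greater than $\tau_j$.

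Therefore some $(j+1)$-block $J$ contains at least $\ell_{j+1}/(2q\ell_j)$ $j$-blocks $I$ with $\Sigma(I)=\Sigma(J)$ and duration at most $\tau_j$. Call these blocks *selected*, and write $\Sigma=\Sigma(J)$.

*A product region.* Let $W,W'$ be the first and last hyperplanes of $J$. Geodesics from $x$ to $\pi_C(y)$ correspond to linear extensions of the nesting order on the hyperplanes separating these points. So one such geodesic crosses the members of the order interval $[W,W']$ consecutively. Let $\beta$ be the convex hull of that subpath. Then $\beta\subset bA_\Sigma\subset C$ for some $b$, and every point of $\beta$ lies on a geodesic from $x$ to $y$.

For a selected block $I=\{i,\dots,i'\}$, put
$$E_I=\pi_{F_i}(F_{i'}),\qquad w_I=\pi_{F_i}(u_{i'})\in E_I,\qquad p_I=\pi_\beta(w_I).$$
Since $\beta$ intersects $F_i$ and $F_{i'}$, it intersects $E_I$, and therefore $p_I\in E_I$. A hyperplane crossing $E_I$ crosses all of $[W_i,W_{i'}]$, so its label lies in $\Sigma^\perp$. Thus $w_I=p_Ia_I$ with $a_I\in A_{\Sigma^\perp}$. Also $d(w_I,u_i)\le\tau_j$. So there is $c_I$ of length at most $\tau_j+\lambda$ with $p_Ia_Ic_I\in L$.

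If a selected block $I$ precedes a selected block $I'$, then
$$d(x,p_I)<d(x,p_{I'}).\tag{4.2}$$
To see this, let a hyperplane $U$ separate $x$ from $p_I$. If $U$ does not cross $\beta$, it also separates $x$ from $p_{I'}$. If it does cross $\beta$, it has the same label as some $U'\in[W_i,W_{i'}]$. Now $U'$ separates $x$ from $p_{I'}$ but not from $p_I$. So $U$ precedes $U'$, and again $U$ separates $x$ from $p_{I'}$. The hyperplane $W_i$ makes the inequality strict.

*Shortening.* By (4.1) there are selected blocks $I,I'$, with $I$ preceding $I'$, such that $c_I=c_{I'}$ and $g:=p_{I'}p_I^{-1}\in A_1$. Then $L$ contains
$$(p_{I'}a_{I'}c_{I'})(p_Ia_Ic_I)^{-1}=g\cdot(p_Ia_{I'}a_I^{-1}p_I^{-1})\in bA_\Sigma b^{-1}\times bA_{\Sigma^\perp}b^{-1}.$$
So $g$ is a product of some of the factors of an element of $L$. Since $L$ is factor-closed, (i) gives $g\in L$. Thus $gx$ lies in $C$ and within $R$ of $L$. But (4.2) gives
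$$d(gx,y)\le d(x,p_I)+d(p_{I'},y)<n,$$
contradicting minimality. ∎

## 5. Adjoining high powers

**Proposition 5.1.** *Let $P$ be convex-cocompact, and let $\Delta\subset\mathcal D$ be a $P$-finite set of directions, none of which meets $P$. Let $A(\Delta)$ be the right-angled Artin group with generators $t_Z$, $Z\in\Delta$, which commute when the directions do. For all large $N$, the group $S=\langle P,Z^N:Z\in\Delta\rangle$ has the following properties.*

*(a) The map $t_Z\mapsto z^N$ induces an isomorphism $A(\Delta)\rtimes P\to S$.*

*(b) $S$ is convex-cocompact.*

*(c) Every $1\neq g\in S$ is a product of elements of $S\cap\operatorname{Pc}(g)$, each of which is $S$-conjugate into $P$ or into some $Z^N$ with $Z\in\Delta$.*

Steps (1) and (3) below adapt the ping-pong argument with Behrstock's inequality used in [CLM].

*Proof.* Choose a $P$-cocompact convex subcomplex $K$ that intersects $\operatorname{Min}(Z)$ for every $Z\in\Delta$, and fix $o\in K$. Let $\mathcal A$ be the set of all axes of members of $\Delta$ that intersect $K$. Let $M$ be the convex hull of $K\cup\bigcup\mathcal A$; it is $P$-invariant.

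By Lemmas 3.1 and 3.2(c), there is $B_1$ with the following property. For every $Z\in\Delta$, at most $B_1$ members of $\mathcal H(Z)$ cross $K$. The same bound holds for $K\cup\ell$ whenever $\ell\in\mathcal A$ is an axis of a direction other than $Z$. Put $D=B_1+B$ and take $N>2(D+1+qB)$. Let $A(\Delta)$ act on $X$ through $t_Z\mapsto z^N$.

**(1)** *If $Z,Z'\in\Delta$ and $d_Z(o,x),d_{Z'}(o,x)>D$ for some $x$, then $Z$ and $Z'$ commute.*

Assume $Z\ne Z'$, and take axes $\ell,\ell'\in\mathcal A$ of $Z,Z'$. More than $B$ hyperplanes $W\in\mathcal H(Z)$ separate $x$ from $K\cup\ell'$. More than $B$ hyperplanes $W'\in\mathcal H(Z')$ separate $x$ from $K\cup\ell$. Each $W$ crosses each $W'$, because the four quadrants contain $x$, $o$, a point of $\ell$ and a point of $\ell'$. By Lemma 3.2(a), $z$ fixes every $W'$. By Lemma 3.2(b), $z\in Z'^\perp$.

**(2)** *If $x\in M$, $Z\in\Delta$ and $d_Z(o,x)>D$, then every hyperplane separating two points of $Zx$ lies in $\mathcal H(Z)$. Consequently $Zx\subset M$ and $x\in\operatorname{Min}(Z)$.*

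Let $\ell\in\mathcal A$ be an axis of $Z$, and let $W$ separate $x$ from $\ell$. The halfspace of $W$ containing $x$ intersects $K\cup\bigcup\mathcal A$. If it intersects an axis of $Z$, it contains that axis. So it contains a point $y$ of $K$, or of an axis in $\mathcal A$ of another direction. Then $d_Z(x,y)>B$, and the members of $\mathcal H(Z)$ separating $x$ from $y$ cross $W$. By Lemma 3.2(a), $W$ is $Z$-invariant. Thus the same hyperplanes separate $\ell$ from each point of $Zx$, which proves (2).

Say that $n\in A(\Delta)$ *starts* (or *ends*) *with $Z$* if some reduced word for $n$ starts (or ends) with $t_Z^{\pm1}$.

**(3)** *Let $n=t_Z^kn'$, where $k\ne0$ and $n'$ does not start with $Z$. Let $y$ satisfy $d_Y(o,y)\le D+1$ whenever $n$ ends with $Y$. Then $d_Z(o,n'y)\le D+1$.*

We use induction on the length of $n$. Write a reduced word for $n'$ as $cn_1$, where $c$ is the longest prefix whose letters commute with $t_Z$. Then $c$ acts as an element of $Z^\perp$, so $d_Z(o,n'y)=d_Z(o,n_1y)$. If $n_1=1$, then $n$ ends with $Z$ and we are done. Otherwise $n_1$ starts with some $Y$ that does not commute with $Z$. The induction hypothesis for $n_1$ gives $d_Y(o,n_1y)\ge N-D-1>D$. By (1), $d_Z(o,n_1y)\le D$.

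**Proof of (a).** The hypothesis of (3) holds for every $y\in K$. So if $n$ starts with $Z$ and $p\in P$, then $d_Z(o,npo)\ge N-D-1>0$.

**Proof of (b).** Put
$$M_0=\{x\in M: d_Z(o,x)\le d_Z(o,z^{kN}x)\text{ for all }Z\in\Delta,\ k\in\mathbb Z\}.$$

Every $x\in M$ has an $A(\Delta)$-translate in $M_0$. Indeed, by (1) the directions with $d_Z(o,x)>D$ commute pairwise, so there are at most $q$ of them. For each in turn, apply a power of $z^N$ that minimises $d_Z(o,\cdot)$. This does not change $d_Y(o,\cdot)$ for the other directions $Y$ on the list. By (2) and Lemma 3.2(c), it keeps the point in $M$ and changes each remaining $d_Y(o,\cdot)$ by at most $B$. These remaining values end up at most $D+qB<N/2$, so they are minimal too.

Next, $M_0$ lies within bounded distance of $K$. The group $Z^N\times Z^\perp$ acts cocompactly on $\operatorname{Min}(Z)$, uniformly in $Z\in\mathcal D$. Together with (2), this gives $D'$ such that $d_Z(o,x)\le D'$ for all $x\in M_0$ and $Z\in\Delta$. If $d(x,K)>qD'$, then more than $D'$ nested hyperplanes separate $x$ from $K$. The one nearest $x$ crosses some $\ell\in\mathcal A$, so they all do. This contradicts the bound $D'$.

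So $S$ acts cocompactly on the connected subcomplex $SM=\bigcup_{n\in A(\Delta)}nM$, and it remains to prove that $SM$ is locally convex. For this it suffices to show that, if $x\in M_0$ and $x=nx'$ with $x'\in M$, then every edge of $nM$ at $x$ lies in $M$. We use induction on the length of $n$, the case $n=1$ being trivial.

Suppose that $n=n_1t_Z^{\pm1}$ is reduced and $d_Z(o,x')>D+1$. By (2), $z^{\pm N}$ maps $x'$ and its neighbours in $M$ into $M$. So we can replace $n$ by $n_1$.

If $n\neq1$ has no such expression, then (3) applies with $y=x'$. Writing $n=t_Z^kn'$ as there, we get $d_Z(o,z^{-kN}x)\le D+1$. Since $x\in M_0$, also $d_Z(o,x)\le D+1$. This contradicts $d_Z(x,z^{-kN}x)\ge N$.

**Proof of (c).** The group $S=A(\Delta)\rtimes P$ acts on the universal cover of the Salvetti complex of $A(\Delta)$, preserving edge orientations, with $P$ as the stabiliser of the vertex $1$. An automorphism of a CAT(0) cube complex, no power of which inverts a hyperplane, fixes a vertex or translates a combinatorial geodesic line [Hag]. In the first case $g$ is conjugate into $P$.

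In the second case, we show that $n_0Zn_0^{-1}\le\operatorname{Pc}(g)$ for every edge $(n_0,n_0t_Z^{\pm1})$ of the line. This suffices. Indeed, conjugate so that the line passes through $1$, and write $g=np$. Then $n$ is a product of the elements $n_0z^{\pm N}n_0^{-1}$ associated with one period of the line, and so $p\in\operatorname{Pc}(g)$ too.

After conjugating, and replacing $g$ by $g^{-1}$ if necessary, assume that the edge is $(1,t_Z)$ and points in the direction of translation. For $k\ge1$ we can write
$$g^k=t_Z^an'p^k,\qquad g^{-k}=t_Z^{-b}n''p^{-k},$$
where $a\ge1$, $b\ge0$, and $n',n''$ do not start with $Z$. By (3), both $d_Z(z^{aN}o,g^ko)$ and $d_Z(z^{-bN}o,g^{-k}o)$ are at most $D+1$. The members of $\mathcal H(Z)$ separating $o$ from $z^No$ also separate $z^{-bN}o$ from $z^{aN}o$. So at least $N-2D-2>B$ of them separate $g^{-k}o$ from $g^ko$. Hence there are more than $B$ hyperplanes $W\in\mathcal H(Z)$ that do so for infinitely many $k$.

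Each such $W$ crosses every $g$-invariant standard coset $C$. Otherwise $W$ would separate $C$ from $g^jo$ for infinitely many $j$, so that $g^{-j}W$ would separate $C$ from $o$. Then a power of $g$ would fix $W$, and hence so would $g$. This is impossible, as $W$ separates two points of $\langle g\rangle o$. Take $C$ with stabiliser $\operatorname{Pc}(g)$. Lemma 3.2(a) gives $Z\le\operatorname{Pc}(g)$. ∎

## 6. Trees in which prescribed directions are elliptic

**Proposition 6.1.** *There are a finite-index subgroup $A'\le A$ and $A'$-trees $T_1,\dots,T_k$ with convex-cocompact cell stabilisers such that:*

*(a) for every $Z\in\mathcal D$, the group $Z\cap A'$ fixes a vertex in each $T_i$;*

*(b) a convex-cocompact subgroup of $A'$ that fixes a vertex in each $T_i$ is abelian.*

*Proof.* Call two hyperplanes *linked* if they are equal, cross, or lie in a common $\mathcal H(Z)$ with $Z\in\mathcal D$.

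The group $\operatorname{Stab}W$ has finitely many orbits on the hyperplanes crossing $W$, and on the directions $Z\in\mathcal D$ with $W\in\mathcal H(Z)$. So, for hyperplanes $W,W'$, the set of $a\in A$ such that $aW'$ is linked to $W$ is a finite union of sets of the forms
$$\operatorname{Stab}(W)\,a\operatorname{Stab}(W')\qquad\text{and}\qquad\operatorname{Stab}(W)\,Z\,a\operatorname{Stab}(W').$$
It is closed by product separability.

Put $R=q(2B+1)+1$. There are finitely many $A$-orbits of unlinked pairs $W,W'$ with $|[W,W']|\le R$. Choose a finite-index normal subgroup $A'$ that avoids the corresponding closed sets. Call two $A'$-orbits of hyperplanes linked if they have linked representatives. Then:

(†) *If $W,W'$ are disjoint, $|[W,W']|\le R$, and their $A'$-orbits are linked, then $[W,W']\subset\mathcal H(Z)$ for some $Z\in\mathcal D$.*

Let $\Lambda$ be the graph of $A'$-orbits of hyperplanes, with two orbits adjacent if they have crossing representatives. The special complex $A'\backslash X$ maps by a local isometry to the Salvetti complex of the right-angled Artin group $A(\Lambda)$ [HW1]. This embeds $A'$ in $A(\Lambda)$, and $X$ convexly in the corresponding universal cover. Consequently, intersections of $A'$ with parabolic subgroups of $A(\Lambda)$ are convex-cocompact in $A$. Also, the support in $A(\Lambda)$ of $1\neq g\in A'$ consists of the orbits of the hyperplanes crossing an axis of $g$.

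For $w\in\Lambda$, let $\Lambda_w$ be the set of orbits linked to $w$. It contains $w$ and its neighbours, so
$$A(\Lambda)=A(\Lambda\setminus w)*_{A(\Lambda_w\setminus w)}A(\Lambda_w).$$
Let $T_1,\dots,T_k$ be the Bass–Serre trees of these splittings. An element is elliptic in all of them if and only if the members of its support are pairwise linked. This proves (a).

Let $P$ be as in (b) and let $g\in P$ be irreducible in $A$. We claim that its direction lies in $\mathcal D$. Consider the hyperplanes crossing an axis of $g$; their orbits are pairwise linked. Write $W<W'$ if $W,W'$ are disjoint and $W$ is crossed first.

If $|[W,W']|>m\geq 1$, then some $W_1\in[W,W']$ satisfies
$$m<|[W_1,W']|\le qm+1.\tag{6.1}$$
Indeed, take $W_1$ maximal subject to the first inequality. The minimal members of $[W_1,W']\setminus\{W_1\}$ cross pairwise, so there are at most $q$ of them, which gives the second inequality.

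By (6.1) and (†), there is an interval $J=[W,W']\subset\mathcal H(Z)$ with $Z\in\mathcal D$ and $|J|>2B+1$. Suppose that some $W''>W$ is not in $\mathcal H(Z)$, and take a minimal one. It does not cross $W$, so by Lemma 3.2(a) it crosses at most $B$ members of $J$. It lies below no member of $J$, since $W''\notin J$. Therefore $|[W,W'']|>B+1$.

By (6.1) and (†), some subinterval $[W_1,W'']$ with more than $B+1$ members lies in $\mathcal H(Z')$, with $Z'\in\mathcal D$. By minimality, all its members except $W''$ lie in $\mathcal H(Z)$. Lemma 3.2(c) gives $Z'=Z$, a contradiction. So $g^jW\in\mathcal H(Z)$ for all $j\geq0$. Applying Lemma 3.2(c) with $\mathcal D$ enlarged to contain the direction of $g$, we get $g\in Z$. This proves the claim.

Suppose that $P$ is non-abelian. Being factor-closed, it is met by two non-commuting directions $Z,Z'$, and these lie in $\mathcal D$. By Proposition 5.1, for suitable $N$ the group $F=\langle Z^N,Z'^N\rangle\le P$ is free of rank two and convex-cocompact. It is factor-closed and contains no $\mathbb Z^2$, so all its non-trivial elements are irreducible. By the claim and Lemma 3.3(b), $F$ has only finitely many conjugacy classes of maximal cyclic subgroups, which is false. ∎

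## 7. An automorphism-invariant separable system

Let $H\le A$ be convex-cocompact, and put
$$\mathcal F=\{S\le H:\varphi(S)\text{ is convex-cocompact for every }\varphi\in\operatorname{Aut}H\}.$$

**Theorem 7.1.** *$\mathcal F$ is an $\operatorname{Aut}H$-invariant separable system.*

The closure properties and (S1) are immediate, and (S2) follows from product separability. The rest of this section proves (S3).

### Saturated pairs

For $1\neq g\in H$, let $E(g)$ be the centre of $C_H(g)$. It is convex-cocompact and is met by all directions of $g$. Moreover $E(\varphi g)=\varphi E(g)$ for $\varphi\in\operatorname{Aut}H$. Note that a factor-closed abelian subgroup of rank $k$ is met by exactly $k$ directions, and is virtually the product of its intersections with them.

For irreducible $g\in H$, let $E_0(g)$ be the centre of $H\cap g^\perp$. It is convex-cocompact and depends only on $\operatorname{Pc}(g)$. The group $\langle g\rangle\times(H\cap g^\perp)$ has finite index in $C_H(g)$. By uniqueness of roots, $\langle g\rangle\times E_0(g)$ is therefore a finite-index subgroup of $E(g)$.

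Let $\mathcal Z$ be the set of directions that meet $E_0(g)$ for some irreducible $g\in H$. It is $H$-finite by Lemma 3.3(a). Let $\mathcal D$ be the set of $A$-conjugates of members of $\mathcal Z$.

Say that $Z\in\mathcal Z$ *dominates* $1\neq g\in H$ if $C_H(g)$ centralises $Z$, or equivalently if $Z$ meets $E(g)$. At most $q$ directions dominate a given element. Say that $Z$ dominates $Y\in\mathcal Z$ if it dominates the non-trivial elements of $Y\cap H$. This is a preorder on $\mathcal Z$.

A *saturated pair* $(P,\Delta)$ consists of a convex-cocompact subgroup $P\le H$ and a $P$-finite set $\Delta\subset\mathcal Z$ with the following property: $\Delta$ contains every $Z\in\mathcal Z$ that dominates an irreducible element of $P$ or a member of $\Delta$. Put
$$S_N(P,\Delta)=\langle P,\ Z^N:Z\in\Delta\rangle .$$
We always take $N$ *sufficiently divisible*, meaning any multiple of a suitable positive integer. Then $S_N(P,\Delta)\le H$, we have $Z^N\le P$ for each $Z\in\Delta$ that meets $P$, and Proposition 5.1 applies to the remaining members of $\Delta$.

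**Lemma 7.2.** *If $(P,\Delta)$ is saturated, then $S=S_N(P,\Delta)$ lies in $\mathcal F$ for sufficiently divisible $N$.*

*Proof.* Let $\varphi\in\operatorname{Aut}H$. By Proposition 5.1, $S$ is convex-cocompact, so it is a virtual retract of $H$. Hence $\varphi(S)$ is a virtual retract of $H$, and so of $A$. By Proposition 4.1, it suffices to show that for $1\neq g\in S$ every direction of $\varphi(g)$ meets $\varphi(S)$.

A power of $g$ is a product of commuting irreducible elements $g_i\in S$, and each direction of $\varphi(g)$ is a direction of some $\varphi(g_i)$. So assume that $g$ is irreducible, and put $U=H\cap\operatorname{Pc}(g)$.

Call $f\in S$ *basic* if it is $S$-conjugate to an irreducible element of $P$ or of some $Z^N$, $Z\in\Delta$. Saturation implies that $E(f)$ is virtually contained in $S$ for basic $f$. So $E(\varphi f)$ is virtually contained in $\varphi(S)$, and every direction of $\varphi(f)$ meets $\varphi(S)$.

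An element of $U$ that is $S$-conjugate into $P$ has a power that is a product of basic elements of $U$. So Proposition 5.1(c) gives:

(‡) *$U$ contains a basic element, and every homomorphism $U\to\mathbb Z$ that is non-zero on $g$ is non-zero on some basic element of $U$.*

If $U$ is abelian, it lies in the direction of $g$. Then $g$ has a power in common with a basic element, and we are done.

Suppose that $U$ is non-abelian. The centraliser formula gives $C_H(U)=H\cap g^\perp$. So $\varphi E_0(g)$ is the centre of $C_H(\varphi U)$, and is therefore convex-cocompact. It has corank one in $E(\varphi g)$. Hence all but at most one of the directions of $\varphi(g)$ meet $\varphi E_0(g)$.

Let $Y$ be a direction of $\varphi(g)$ that meets $\varphi E_0(g)$. Then $\varphi(U)$ centralises $Y$, and the homomorphism
$$U\xrightarrow{\ \varphi\ }C_A(Y)=Y\times Y^\perp\longrightarrow Y$$
is non-trivial on $g$. By (‡) it is non-trivial on a basic element $f$. So $Y$ is a direction of $\varphi(f)$, and $Y$ meets $\varphi(S)$.

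Thus all but at most one of the directions of $\varphi(g)$ meet $\varphi(S)$. Since $\varphi(g)\in\varphi(S)$, the remaining one does too. ∎

Call a saturated pair *tame* if $S_N(P,\Delta)$ has finite height in $\mathcal F$ for sufficiently divisible $N$.

**Lemma 7.3.** *Let $(P,\Delta)$ be saturated, and let $P$ act cocompactly on a tree $T$ with convex-cocompact stabilisers $P_\sigma$. Let $(T_Z)_{Z\in\Delta}$ be a $P$-equivariant family of non-empty subtrees, and put $\Delta_\sigma=\{Z:\sigma\subset T_Z\}$. Suppose that:*

*(a) $C_P(Z)$ acts cocompactly on $T_Z$;*

*(b) $T_Y\cap T_Z\ne\emptyset$ whenever $Y$ and $Z$ commute;*

*(c) $Z\cap P$ fixes a vertex of $T_Z$;*

*(d) all pairs $(P_\sigma,\Delta_\sigma)$ are saturated, and those at vertices are tame.*

*Then $(P,\Delta)$ is tame.*

Note that (a) already makes each $\Delta_\sigma$ a $P_\sigma$-finite set.

*Proof.* Put $S=S_N(P,\Delta)$ and $S_\sigma=S_N(P_\sigma,\Delta_\sigma)$. The family $(S_\sigma)$ is $P$-equivariant, and $S_e\le S_v$ when $v$ is an endpoint of $e$. In the finite graph of groups for $P$ over $P\backslash T$, replace each $P_\sigma$ by $S_\sigma$, using the same conjugations as edge maps. Let $\widetilde S$ be the resulting fundamental group.

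There are natural maps $P\to\widetilde S\to S$. There are also embeddings $\iota_\sigma\colon S_\sigma\to\widetilde S$, for all cells $\sigma$ of $T$, which are $P$-equivariant, compatible with incidence, and extend $P_\sigma\to\widetilde S$.

Since $T_Z$ is connected, $\tilde t_Z=\iota_\sigma(z^N)$ does not depend on the cell $\sigma$ of $T_Z$. These elements and the image of $P$ generate $\widetilde S$. If $Z$ meets $P$, then $\tilde t_Z$ is the image of $z^N\in P$, by (c). By (b) and equivariance, the other $\tilde t_Z$ satisfy the relations of the semidirect product in Proposition 5.1(a). We obtain a surjection $S\to\widetilde S$ whose composite with $\widetilde S\to S$ is the identity. Hence $S\cong\widetilde S$.

For sufficiently divisible $N$, all the groups $S_\sigma$ lie in $\mathcal F$ by Lemma 7.2. They have finite height by (d) and monotonicity. So $S$ has finite height. ∎

**Lemma 7.4.** *A saturated pair $(P,\Delta)$ with $P$ abelian is tame.*

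*Proof.* Call $Z\in\Delta$ *central* if it commutes with $P$ and with every member of $\Delta$. Let $c\le q$ be the number of central members. We use lexicographic induction on $(q-c,\,|P\backslash\Delta|)$. If all members are central, then $S_N(P,\Delta)$ is abelian. So assume that some member is non-central.

Some non-central member dominates no irreducible element of $P$. Suppose otherwise. A direction dominating an element of the abelian group $P$ commutes with $P$, so all of $\Delta$ would commute with $P$. A direction dominating an element of $P$ would then commute with all of $\Delta$, so every member would be central.

Among the non-central members that dominate no irreducible element of $P$, choose $Z$ minimal for domination. This is possible because chains have at most $q$ members. Let
$$J=\{Y\in\Delta:C_H(Y)=C_H(Z)\},$$
and let $PJ$ be the union of the $P$-translates of $J$. A member of $\Delta$ dominated by $Z$ is non-central and dominates no irreducible element of $P$, so it lies in $J$. It follows that $(P,\Delta\setminus PJ)$ is saturated.

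If a member of a translate $pJ$ commutes with $Z$, then so does $pZp^{-1}$. These two directions have the same support, so they are equal, and $p\in C_P(Z)$. Thus the stabiliser of $J$ is $C_P(Z)$, and members of distinct translates of $J$ do not commute.

Let $T$ be the star whose centre is fixed by $P$ and whose leaves are the translates $pJ$. For $Y\in pJ$, let $T_Y$ be the leaf $pJ$. For $Y\in\Delta\setminus PJ$, let $T_Y$ be the subtree spanned by the centre and the leaves whose members commute with $Y$. Condition (a) of Lemma 7.3 follows from Lemma 3.3(c), and (b) follows from the previous paragraph. Condition (c) holds because no member of $PJ$ meets $P$.

Let $\Delta'$ be the set of members of $\Delta$ that commute with $Z$. The pairs at the centre, at the leaf $J$, and at the edge between them are, respectively,
$$(P,\Delta\setminus PJ),\qquad(C_P(Z),\Delta'),\qquad(C_P(Z),\Delta'\setminus PJ).$$
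The second is saturated, because a direction that dominates something commuting with $Z$ also commutes with $Z$. The third is the intersection of the first two, so it is saturated. The first has fewer orbits than $(P,\Delta)$ and no fewer central members, while the second has more central members. Both are tame by induction, and Lemma 7.3 applies. ∎

### Proof of Theorem 7.1

Take $A'$ and $T_1,\dots,T_k$ from Proposition 6.1. We prove by downward induction on $j$ that a saturated pair $(P,\Delta)$ is tame whenever $P\le A'$ fixes a vertex in each of $T_1,\dots,T_j$. For $j=k$ this follows from Proposition 6.1(b) and Lemma 7.4.

Let $j<k$. Choose a $P$-cocompact subtree $T\subset T_{j+1}$ and a vertex $v_0$ of $T$. We define three sets of pairs $(Z,\sigma)$, where $Z\in\Delta$ and $\sigma$ is a cell of $T$.

* $\Omega_1$ consists of the pairs for which $Z$ dominates an irreducible element $g\in P_\sigma$. Such a $Z$ contains $g$ or meets $E_0(g)$. So Lemma 3.3(a),(b), applied to $P_\sigma$, shows that $\Omega_1$ is $P$-finite.
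* $\Omega_2$ is the union of the $P$-orbits of $(Y,v_0)$ and $(Z,v_0)$, where $(Y,Z)$ runs over orbit representatives of the commuting pairs in $\Delta$, including those with $Y=Z$. It is $P$-finite by Lemma 3.3(c).
* $\Omega$ consists of the pairs $(Z,\sigma)$ for which $Z$ dominates some $Y$ with $(Y,\sigma)\in\Omega_1\cup\Omega_2$. It is $P$-finite, since at most $q$ directions dominate $Y$.

Let $T_Z$ be the smallest subtree containing all cells $\sigma$ with $(Z,\sigma)\in\Omega$. The finitely generated group $C_P(Z)$ has finitely many orbits on these cells, so it acts cocompactly on $T_Z$. This is condition (a) of Lemma 7.3. Condition (b) follows from the definition of $\Omega_2$. Condition (c) follows from Proposition 6.1(a) and the definition of $\Omega_1$.

If $Z$ dominates $Y$, then $T_Y\subset T_Z$. Together with the definition of $\Omega_1$ and the saturation of $(P,\Delta)$, this shows that every $(P_\sigma,\Delta_\sigma)$ is saturated. These pairs are tame by induction, because $P_\sigma$ also fixes a vertex of $T_{j+1}$. So $(P,\Delta)$ is tame.

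Finally, apply the case $j=0$ to the saturated pair $(H\cap A',\mathcal Z)$. For sufficiently divisible $N$, the associated group is $H\cap A'$. So $H$ has finite height. ∎

## 8. Proofs of the main theorems

Let $G$ be virtually compact special. Choose a finite-index normal subgroup $H$ that is convex-cocompact in a right-angled Artin group $A$. By Theorem 7.1, $H$ carries a $G$-invariant separable system, so Theorem 2.5 applies.

**Proof of Theorem B.** The group $C_H(Q)$ has finite index in $C_G(Q)$ and in $N_G(Q)$. So the first assertion follows from Theorem 2.5(a) and Lemma 2.1.

The bijection now follows from [BZ, Corollary D]. Its hypotheses are that $G$ and the normalisers of its finite solvable subgroups are residually finite, good and of finite virtual cohomological type, and that the closures of these normalisers are their profinite completions. Finite virtual cohomological type follows from type $FP_\infty$ and finite virtual cohomological dimension. ∎

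**Proof of Theorem A.** The class of virtually compact special groups is closed under finite-index subgroups, so it suffices to prove that $G$ is conjugacy separable. By Theorem 2.5, elements of finite order have closed conjugacy classes in every virtually compact special group. We reduce to this case by passing to a centraliser, as in [CZ, MZ].

Let $x\in G$ have infinite order, and suppose that $y=\gamma^{-1}x\gamma\in G$ with $\gamma\in\widehat G$. After conjugating $y$ in $G$, we may assume $\gamma\in\widehat H$. Choose $m\geq1$ with $h=x^m\in H$. By [M, Corollaries 2.1 and 12.3], $H$ is conjugacy separable and $C_{\widehat H}(h)=\overline{C_H(h)}$. So, after conjugating $y$ again, we may assume that $y^m=h$ and $\gamma\in\overline{C_H(h)}$.

Put $C=C_G(h)$. Its finite-index subgroup $C_H(h)$ lies in $\mathcal F$, so $\overline C=\widehat C$. Thus $x,y\in C$ are conjugate in $\widehat C$.

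Let $Z_1,\dots,Z_k$ be the directions of $h$, and put $E=H\cap(Z_1\times\dots\times Z_k)$. Each $Z_i$ meets $H$, so $E\times(H\cap h^\perp)$ has finite index in $C$. Therefore $C/\langle h\rangle$ is virtually $\mathbb Z^{k-1}\times(H\cap h^\perp)$, and in particular it is virtually compact special.

The images of $x$ and $y$ in $C/\langle h\rangle$ have finite order and are conjugate in its profinite completion, so they are conjugate in $C/\langle h\rangle$. Hence $y$ is conjugate in $C$ to $xh^j$ for some $j$. Taking $m$-th powers gives $h=h^{1+jm}$, so $j=0$. Thus $x$ and $y$ are conjugate in $G$. ∎

**Remark 8.1.** The same proof covers the virtual retracts in [CRZ, Theorem 1.1]. Let $H\lhd G$ have finite index and be a virtual retract of a compact special toral relatively hyperbolic group $K$. Take $\mathcal F$ to be the $\operatorname{Aut}H$-invariant family of finitely generated undistorted subgroups of $H$. These are exactly the relatively quasiconvex subgroups of $K$ contained in $H$, and they are closed under intersection [Hr]. Their products are separable by [MM, Theorem 1.8] and [SW, Corollary 6.4]. The trees dual to the hyperplanes of each label give (S3), since their stabilisers are intersections of $H$ with convex-cocompact subgroups of $K$. So Theorem 2.5 applies. The infinite-order step also goes through, because $C_H(h)$ is an abelian member of $\mathcal F$.
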